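\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\p}{\partial}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\begin{document}
\title{On the long time behaviour of the pluriclosed flow on Inoue surfaces of class VII$_0^+$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the pluriclosed flow on parabolic, hyperbolic and half Inoue surfaces, with arbitrary initial metric. We prove that it always has a singularity at infinite time: the curvature grows at least like a power of $t$. Nevertheless Perelman's energy converges, and its limit is the energy of the standard Hopf surface with the same flux. We also compute the asymptotics of the weighted volume form, which in the hyperbolic case are governed by a continued fraction.
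\end{abstract}
\tableofcontents

\section{Introduction}

The surfaces of class VII$_0^+$ are the minimal compact complex surfaces with $b_1=1$ and $b_2>0$. Dloussky \cite{D} proved that those which have a numerically anticanonical divisor contain a global spherical shell, and deduced which of them can be bihermitian. A proof that all of them contain a shell has now been announced \cite{OAI}. What is still missing is a geometrization, since no canonical metric is known on these surfaces in general.

The pluriclosed flow of Streets and Tian \cite{ST1,ST2} was introduced with this aim, and Streets \cite{S2} has formulated conjectures on its limits. Long time existence is known on minimal non-K\"ahler surfaces of non-negative Kodaira dimension \cite{GJS}, and the maximal existence time has recently been determined on K\"ahler manifolds \cite{S4}. The standard Hopf metric is a fixed point, and other Hopf surfaces carry steady solitons \cite{SU}. In class VII$_0^+$, Streets and Tian \cite{ST2} excluded nonsingular solutions of the volume normalized flow. This leaves open the following\medskip

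\noindent{\bf Question}: On a surface of class VII$_0^+$, does the flow itself keep bounded curvature? Which value does Perelman's energy reach?\medskip

We answer it, for all initial metrics, on Inoue surfaces. By \cite{D} and \cite{FP}, the parabolic and hyperbolic ones are the natural home of anti-self-dual bihermitian metrics in this class.

The {\bf flux} of a pluriclosed metric $\omega$ is the absolute value of the integral of $d^c\omega$ over the sphere of a shell. We normalize it to be $1$ for the Hopf metric $\omega_H=i\sum d\zeta_j\wedge d\bar\zeta_j/|\zeta|^2$. It is positive and constant along the flow. Let $\lambda(\omega)$ be Perelman's energy with torsion (see 1.3), normalized by $\lambda(\omega_H)=1$. Let $\Lambda(t)$ be the supremum of $1+|Rm|+|H|^2+|\nabla H|$ on $X\times[0,t]$, where $H=d^c\omega$ and $Rm$ is the Riemann tensor. The main result is

\begin{Th}\label{main}
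Let $X$ be a parabolic, hyperbolic or half Inoue surface, and $\omega_0$ any pluriclosed metric of flux $1$. The flow $\omega_t$ exists for all $t\ge0$, and there are $c,C>0$ such that for $t\ge2$:\\
1) $\displaystyle 1-C\,\frac{\log t}{t}\le\lambda(\omega_t)\le1$ and $\Vol(X,\omega_t)\le Ct$;\\
2) $\Lambda(t)\ge ct$ if $X$ is parabolic, and $\Lambda(t)\ge c\,t^{1/3}(\log t)^{-4/3}$ otherwise.
\end{Th}

Since $\lambda$ is non-decreasing along the flow, rescaling gives

\begin{Cor}
Every pluriclosed metric on an Inoue surface of class VII$_0^+$ satisfies $\lambda(\omega)\cdot{\rm flux}(\omega)\le1$. The constant is sharp, and every solution of the flow is a maximizing family.
\end{Cor}

In section 1 we prove a comparison theorem, valid on any compact surface: two solutions in the same Aeppli class have the same weighted volume form, up to a bounded factor and a unit shift of time. In section 2 we show that each Aeppli class of an Inoue surface contains a metric whose lift is invariant under a torus, and we give an extension criterion. In section 3 we study invariant solutions through their moment maps. In section 4 we prove theorem \ref{main} and compute the asymptotics of the weighted volume form (theorem \ref{asym}). Existence is only a preliminary step; our subject is the behaviour at infinity.

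The dilaton and the monotonicity of the weighted scalar curvature are due to Streets \cite{S3}, and our comparison theorem extends this monotonicity to families of solutions. The reduction of the flow to a $1$-form and a function comes from \cite{S1}. Toric solutions were studied on Fano varieties in \cite{ASU}.

\begin{Rem}{\rm 1) Hyperbolic and half Inoue surfaces are the even and odd Inoue-Hirzebruch surfaces of \cite{D}. A half Inoue surface is doubly covered by a hyperbolic one, and the covering preserves $\lambda$, $\Lambda$ and the flux. We therefore treat only the parabolic and hyperbolic cases.\\
2) We do not treat intermediate surfaces or Enoki surfaces without an elliptic curve, and we do not identify pointed limits of the flow. We have no reason to think that the exponent $1/3$ is optimal.}
\end{Rem}

\noindent{\bf Unless otherwise stated, the constants $c,C>0$ depend on the initial data but not on time.}

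\section{Comparison of solutions in an Aeppli class}

In this section $X$ is any compact complex surface.

\subsection{Evolution equations}

Write $\omega=ig_{j\bar k}d\zeta^j\wedge d\bar\zeta^k$, $dd^c=i\p\bar\p$, $dV=\omega^2/2$, and
$$v=\det g,\qquad T_{jp\bar q}=\p_jg_{p\bar q}-\p_pg_{j\bar q},\qquad\tau_j=g^{p\bar q}T_{jp\bar q}.$$
Let $\Delta=g^{p\bar q}\p_p\p_{\bar q}$ and $\Box=\p_t-\Delta$, and let $s_C=-\Delta\log v$ be the Chern scalar curvature. For a $(1,0)$-form $\alpha$ put
$$\dv\alpha=g^{p\bar q}\p_{\bar q}\alpha_p,\qquad(\cD\alpha)_{j\bar k}=\p_{\bar k}\alpha_j+\p_j\overline{\alpha_k}.$$
The pluriclosed flow is
\begin{equation}\label{flow}
\p_tg=\cD\vartheta,\qquad\vartheta=\tfrac12\p\log v-\tau .
\end{equation}
On a surface it can also be written $\p_tg=-S+|\tau|^2g$, where $S$ is the second Chern-Ricci tensor \cite{ST1}. Using $dd^c\omega=0$ one has
\begin{equation}\label{basic}
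\p_p(vg^{p\bar q})=vg^{p\bar q}\tau_p,\qquad\dv\tau=-|\tau|^2,\qquad\Box\log v=2|\tau|^2 .
\end{equation}
In particular $\int\Delta h\,dV=\int\la\p h,\tau\ra dV=0$ for every function $h$ on $X$.

The {\bf dilaton} $\psi\geq0$ is the solution of $\Box\psi=2|\tau|^2$, $\psi(0)=0$. Fix a smooth volume form, with local density $v_0$, and put
$$N=\psi-\log(v/v_0),\qquad\chi=dd^c(\psi-\log v),\qquad\sigma=\tr_\omega\chi=\p_tN,$$
$$\xi=\tfrac12\p\psi-\tau,\qquad dm=e^{-\psi/2}dV,\qquad Z=\int_Xdm .$$
Thus $e^{-N}$ is the density of the weighted volume form $e^{-\psi}dV$. By (\ref{basic}),
\begin{equation}\label{dm}
\frac d{dt}\int h\,dm=\int\bigl(\Box h-(\sigma-|\xi|^2)h\bigr)dm,\qquad\int\dv\alpha\,dm=\int\la\alpha,\xi\ra dm .
\end{equation}

Define an operator on $(1,0)$-forms by
$$(L\alpha)_j=\p_j\dv\alpha-g^{p\bar q}\p_{\bar q}(\p_j\alpha_p-\p_p\alpha_j),$$
so that $L\p h=\p\Delta h$. In a unitary frame put
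$$R(\alpha)_{r\bar p}=\overline{T_{jp\bar r}}\,\alpha_j,\qquad(T\cdot\kappa)_j=T_{jp\bar q}\,\kappa_{q\bar p}.$$
Then $\la T\cdot\kappa,\alpha\ra=\la\kappa,R(\alpha)\ra$ and $|R(\alpha)|^2=|\tau|^2|\alpha|^2$.

\begin{Lem}\label{bochner}
If $\p_t\alpha=L\alpha+E$, then for the Chern connection
$$\Box|\alpha|^2=-|\nabla\alpha|^2-|\bar\nabla\alpha+R(\alpha)|^2+2\re\la E,\alpha\ra .$$
\end{Lem}
Proof: We have $(L\alpha)_j=\nabla_p\nabla_{\bar p}\alpha_j-T_{jp\bar r}\nabla_{\bar p}\alpha_r$. The term in $S$ coming from $\p_tg^{-1}$ cancels the commutator $[\nabla_p,\nabla_{\bar p}]$. There remains
$$-|\nabla\alpha|^2-|\bar\nabla\alpha|^2-|\tau|^2|\alpha|^2-2\re\la\bar\nabla\alpha,R(\alpha)\ra+2\re\la E,\alpha\ra.\eqno\Box$$

Hence if $\Box h=0$, then $|\p h|^2$ and $2t|\p h|^2+h^2$ are subsolutions, and
\begin{equation}\label{smooth}
|\p h|\le t^{-1/2}\sup|h(0)| .
\end{equation}

A {\bf torsion potential} is a $(2,0)$-form $b$, defined on an open set, with $\p_{\bar k}b_{12}=T_{12\bar k}$ and $\p_tb=-\p\tau$. By (\ref{flow}), the second equation preserves the first. The next lemma is a form of the subsolution property of \cite{S1,JS}.

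\begin{Lem}\label{potential}
For a torsion potential, $\Box\bigl(\log(1+|b|^2)+\psi/2\bigr)\le0$.
\end{Lem}
Proof: Write $b$ for $b_{12}$ and put $y=\frac12\log v$. From $\tau_1=g^{2\bar q}b_{\bar q}$, $\tau_2=-g^{1\bar q}b_{\bar q}$ and (\ref{basic}) we get
$$\Box y=e^{-2y}|\bar\p b|^2,\qquad\Box b=-2g^{p\bar q}y_pb_{\bar q}.$$
Let $U=e^y+|b|^2e^{-y}$. At a point where $g$ is the identity matrix,
$$\Box U=-\sum_p|b_p-by_p|^2-\sum_p|y_p+b\,\overline{b_{\bar p}}|^2,\qquad U_p=\bar b(b_p-by_p)+(y_p+b\,\overline{b_{\bar p}}).$$
By the Cauchy-Schwarz inequality $U\Box U+|\p U|^2\le0$, that is $\Box\log U\le0$. Finally $\Box y=\Box\psi/2$.\qed

\subsection{The comparison theorem}

Let $g^0,g^1$ be pluriclosed metrics in the same Aeppli class, i.e. $g^1-g^0=\cD\alpha_0$ for some $\alpha_0$. Consider the flows starting from $(1-s)g^0+sg^1$, $0\le s\le1$. Wherever they exist, $N$ and $Z$ are smooth in $(s,t)$.

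\begin{Th}\label{compare}
Let $Y=\p_t+a\p_s$ with $a\in\{0,1,-1\}$. There is a constant $C$, independent of $s$ and $t$, such that
$$YN\ge-C,\qquad YZ\le CZ,\qquad\sigma\ge|\xi|^2-C .$$
If all these flows are immortal, then for $\{i,j\}=\{0,1\}$
\begin{equation}\label{shift}
N^i(x,t)\le N^j(x,t+1)+C,\qquad Z^i(t+1)\le CZ^j(t).
\end{equation}
\end{Th}
Proof: 1) Under a variation $g'=\cD\alpha$ we have
$$(\log v)'=2\re\dv\alpha,\qquad T'_{jp\bar q}=\p_{\bar q}(\p_j\alpha_p-\p_p\alpha_j).$$
Therefore
\begin{equation}\label{var}
\vartheta'=L\alpha-i\,\p\im\dv\alpha+T\cdot g' .
\end{equation}
For the variation in $t$ we have $\alpha=\vartheta$, and $\dv\vartheta$ is real. Since $\xi-\vartheta=\frac12\p(\psi-\log v)$ and $\Box(\psi-\log v)=0$,
$$\p_t\xi=L\xi+T\cdot\p_tg,\qquad\p_tg=\cD\xi-\chi .$$
For the variation in $s$ we have $\p_sg=\cD\tilde\alpha$ with $\tilde\alpha=\alpha_0+\int_0^t\p_s\vartheta\,dt$. Solve $\Box h=\im\dv\tilde\alpha$, $h(0)=0$, and put $\alpha=\tilde\alpha+i\p h$. As $h$ is real, (\ref{var}) gives
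$$\p_t\alpha=L\alpha+T\cdot\p_sg,\qquad\p_sg=\cD\alpha .$$
Thus $\eta=\xi+a\alpha$ and $\kappa=Yg$ satisfy $\p_t\eta=L\eta+T\cdot\kappa$ and $\kappa=\cD\eta-\chi$.

2) Applying $Y$ to $\p_tN=\tr_\omega\chi$ gives
$$\Box(YN)=-\la\kappa,\chi\ra=|\kappa|^2-2\re\la\kappa,\bar\nabla\eta\ra .$$
With lemma \ref{bochner} this yields
$$\Box\bigl(YN-|\eta|^2\bigr)=\bigl|\kappa-\bar\nabla\eta-R(\eta)\bigr|^2+|\nabla\eta|^2\ge0 .$$
Hence $YN\ge|\eta|^2-C$. For $a=0$ this is $\sigma\ge|\xi|^2-C$.

3) We have $Y\log v=2\re\dv\eta-\sigma$ and $Y\psi=YN+Y\log v$. By (\ref{dm}),
$$YZ=\tfrac12\int\bigl(2\re\la\eta,\xi\ra-\sigma-YN\bigr)dm\le\tfrac12\int\bigl(|\eta|^2+|\xi|^2-\sigma-YN\bigr)dm\le CZ .$$
Integrating along the lines of $\p_t\pm\p_s$ gives (\ref{shift}).\qed

\subsection{Weighted volume and Perelman's energy}

For a positive function $\varrho$ put
$$\cF(\varrho)=\int\Bigl(\frac{|\p\varrho|^2}\varrho+(s_C-|\tau|^2)\varrho\Bigr)dV,\qquad\lambda(\omega)=\inf\Bigl\{\cF(\varrho)\ \Big|\ \int\varrho\,dV=1\Bigr\}.$$
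Up to a factor $2$, this is the functional of Perelman \cite{P} with torsion. For $\omega_H$ one has $s_C=2$ and $|\tau|^2=1$, so $\lambda=1$. We use the following theorem of \cite{OSW} and \cite[\S6]{ST2}: if $\varrho_t\,dV_t$ solves the equation adjoint to $\Box$, then $\cF(\varrho_t)$ is non-decreasing. In particular $\lambda(t):=\lambda(\omega_t)$ is non-decreasing.

\begin{Lem}\label{energy}
1) $-\log Z(t)\ge\int_0^t\lambda-C$.\\
2) If $\lambda$ is bounded above, then $-\log Z(t)\le t\lambda(t)+C$.\\
3) $\lambda(t)\Vol(X,\omega_t)\le C(1+t)$.\\
4) If $b_1(X)$ is odd, then $\Vol(X,\omega_t)\ge c/(1+t)$.
\end{Lem}
Proof: 1) By (\ref{dm}) and integration by parts, $Z'=-\cF(e^{-\psi/2})\le-\lambda Z$.

2) Solve the adjoint equation backwards from the minimizer at time $t$, so that $\cF\le\lambda(t)$ on $[0,t]$. Let $G=-\int(\log\varrho+\psi/2)\varrho\,dV$. By (\ref{basic}),
$$\int\Box(-\log\varrho)\,\varrho\,dV=\int\Bigl(2|\tau|^2-s_C-\frac{|\p\varrho|^2}{\varrho^2}\Bigr)\varrho\,dV,$$
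whence $G'=-\cF$. By Jensen's inequality $G(t)\le\log Z(t)$. At time $0$, $\sqrt\varrho$ is bounded in $W^{1,2}$, so $G(0)\ge-C$. Therefore $t\lambda(t)\ge G(0)-G(t)\ge-C-\log Z(t)$.

3) The degree $\int s_C\,dV=\int\sigma\,dV$ is an affine function of $t$. Take $\varrho$ constant.

4) Since $\int\la\p\psi,\tau\ra dV=0$, theorem \ref{compare} gives
$$\int|\tau|^2dV\le\int|\xi|^2dV\le C(1+t+\Vol).$$
As $b_1$ is odd, some real flat line bundle has non-zero degree \cite{G}. In other words, there is a function $\varphi$ on a cover such that $d\varphi$ is defined on $X$ and $\int dd^c\varphi\wedge\omega_0\ne0$. Let $\varphi$ evolve by the heat equation. Then $|\p\varphi|\le C$ by lemma \ref{bochner}, while $\int\Delta\varphi\,dV=-\int\la\p\varphi,\tau\ra dV$ is a non-zero constant. Hence $c\le\Vol\cdot(1+t+\Vol)$.\qed

\section{Pluriclosed metrics on Inoue surfaces}

\subsection{Toric description}

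We follow \cite[Ch.~4]{O}. On $(\mathbb C^*)^2$ put $z=(-\log|\zeta_1|^2,-\log|\zeta_2|^2)\in\mathbb R^2$. On $\mathbb R^2$ put $\la q,p\ra=p^1q^2-p^2q^1$. The universal cover $\tilde X$ is an open subset of a toric surface, invariant under the compact torus. The rays of the fan are generated by two sets of lattice points $\Sigma_1,\Sigma_2$, and its two-dimensional cones by consecutive points of each set. A generator $\gamma$ of $\pi_1(X)$ acts on $z$ by an affine map with linear part $\Gamma\in SL_2(\mathbb Z)$.

\begin{itemize}
\item {\bf Parabolic case.} Here $\Sigma_1=\{u_j=(j,1)\mid j\in\mathbb Z\}$, $\Sigma_2=\{(1,0)\}$, and $z$ ranges over $\mathbb R^2$. We have $\gamma z=(z^1+nz^2,z^2+\rho)$, with $n=b_2(X)$ and $\rho>0$.

\item {\bf Hyperbolic case.} Here $\gamma z=\Gamma z$, and $\Gamma$ has eigenvalues $k>1$ and $1/k$. The eigenlines bound four open quadrants. Let $\cC_1,\cC_2$ be two adjacent ones, ordered so that $\la\cC_1,\cC_2\ra>0$. Then $z$ ranges over the open half-plane $\mathcal H$ which they span, and $\Sigma_i$ is the set of lattice points on the boundary of $P_i={\rm conv}(\cC_i\cap\mathbb Z^2)$. These polygons encode the continued fraction of the eigendirections. They are dual:
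$$P_1=\{q\mid\la q,w\ra\ge1\ \ \forall w\in\Sigma_2\},\qquad P_2=\{p\mid\la u,p\ra\ge1\ \ \forall u\in\Sigma_1\}.$$
The vertices of each correspond to the edges of the other.
\end{itemize}

We write $u$ for elements of $\Sigma_1$, $w$ for elements of $\Sigma_2$, and $D_u,D_w$ for the corresponding curves. Their images in $X$ form two disjoint connected curves $D_1,D_2$. The form $\Omega=d\zeta_1\wedge d\zeta_2/\zeta_1\zeta_2$ is defined on $X$, and its polar divisor is $D=D_1+D_2$.

Let $l_i=-\log|s_i|^2\ge0$, where $s_i$ is a section defining $D_i$, and let $l=l_1+l_2$. We take $e^{-l}|\Omega|^2$ as the reference volume form. Then
$$\cN:=N+l=\psi-\log\bigl(dV/|\Omega|^2\bigr)$$
solves the heat equation outside $D$. We split $\cN=\cN_1+\cN_2$, where $\Box\cN_i=0$ outside $D_i$ and $\cN_i-l_i$ is smooth on $X$. By the minimum principle $\cN_i\ge-C$.

The maximum principle holds for subsolutions on $X\setminus D$ which are bounded above on compact time intervals. Indeed, one may subtract $\varepsilon\cN$ and let $\varepsilon\to0$.

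\subsection{Invariant metrics}

We call a metric on $X$ {\bf invariant} if, in the coordinates $-\log\zeta_j$, its lift is a real symmetric matrix $g_{jk}(z)$ depending only on $z$.

\begin{Lem}\label{average}
Every Aeppli class of pluriclosed metrics contains an invariant metric. The flow preserves invariance.
\end{Lem}
Proof: Average the lift over the compact torus, which is normalized by $\gamma$, and then with its transpose. The result is a pluriclosed metric on $X$. The group $H^{1,1}_{BC}(X,\mathbb R)$ is spanned by the classes of the curves, which span $H^2(X,\mathbb R)$, and by one exact class \cite{T}. The latter is represented by $dd^c\varphi$, where $\varphi$ is torus invariant and additively automorphic. Averaging does not change the pairings with these classes, so by duality it does not change the Aeppli class.

Let $\omega_0$ be invariant. The Lie derivatives of $\omega_t$ along the torus form a tensor on $X$ with values in a flat bundle. It solves a linear parabolic system with zero initial value, hence vanishes. The transpose of $g(t)$ is then a solution with the same initial value, so it equals $g(t)$.\qed

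Let $g$ be invariant. The pluriclosed condition says that the $1$-form $T_{12k}dz^k$ is closed, so $T_{12k}=\p_kb$ for a function $b(z)$.

Consider a toric chart along a curve, with equation $\zeta=0$, and put $\nu=-\log|\zeta|^2$. Let $e$ be the generator of the corresponding ray. Smoothness of $g$ gives
\begin{equation}\label{bdry}
g(e,\cdot)=O(e^{-\nu}),\quad\tau(e)=O(e^{-\nu}),\quad db=O(e^{-\nu}),\quad\p_e\log v=-1+O(e^{-\nu}).
\end{equation}
Thus $b$ is constant on each curve, hence on each chain of curves, and it descends to $X$. We normalize $b=0$ on $D_2$ and call $\varkappa$ its value on $D_1$.

The form $d^c\omega$ is a universal multiple of $db\wedge d\arg\zeta_1\wedge d\arg\zeta_2$, and $b$ has oscillation $1$ for $\omega_H$. Hence the flux is $|\varkappa|$. It is non-zero, because it is proportional to the degree of a generating real flat bundle \cite{G}.

The forms $b\,\Omega$ and $(b-\varkappa)\Omega$ have simple poles along $D_1$ and $D_2$ respectively, and are smooth elsewhere. Adding $\p\alpha_0$, we obtain such forms for any metric $g+\cD\alpha_0$. So by lemma \ref{average}, every solution has torsion potentials $b^{(i)}$ on $X\setminus D_i$ with a simple pole along $D_i$. Lemma \ref{potential} and the maximum principle give
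\begin{equation}\label{psi}
\log(1+|b^{(i)}|^2)+\psi/2\le\cN_i+C,\qquad i=1,2 .
\end{equation}

\subsection{An extension criterion}

\begin{Prop}\label{extend}
Let $\omega_t$ be a solution on $X\times[0,t_*)$ with $t_*<\infty$. If $N$ is bounded above, the solution extends beyond $t_*$.
\end{Prop}
Proof: Here the constants may depend on $t_*$.

1) By theorem \ref{compare}, $N$ is also bounded below. Both $\cN_i$ are bounded on compact subsets of $X\setminus D$. By the maximum principle, $\cN_2$ is bounded near $D_1$ and $\cN_1$ near $D_2$. By (\ref{psi}), $\psi$ is bounded, and so is $\log(v/v_0)$. Moreover each point has a neighbourhood on which one of the $b^{(i)}$ is bounded.

It now suffices to bound $\Theta=\tr_\omega\omega_0$. Indeed, by \cite[Theorem 1.1]{JS}, two-sided bounds on the metric and a bound on local torsion potentials imply bounds on all derivatives.

2) On a non-K\"ahler surface, an Aeppli class contains a metric if it is positive on the curves of negative self-intersection and pairs with the exact Bott-Chern class with the same sign as a metric (\cite{B}, \cite[\S5]{ST2}). Since $K_X$ is non-negative on curves, the class $[\omega_t]$ satisfies this for all $t$. So there is an affine family of pluriclosed metrics
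$$\hat g_t=g(0)+t\,\p\bar\p\log v_0+t\,\cD\alpha_1,\qquad0\le t\le t_* .$$
Then $g=\hat g+\cD\alpha$, with $\alpha=\int_0^t\bigl(\frac12\p\log(v/v_0)-\tau-\alpha_1\bigr)dt$.

The form $\p\alpha=b^{(i)}(t)-b^{(i)}(0)-t\p\alpha_1$ is bounded. Stokes' formula gives $\int(\omega-\hat\omega)^2=-2\|\p\alpha\|^2$. As the volume is bounded,
\begin{equation}\label{mass}
\int\omega\wedge\omega_0\le C .
\end{equation}

3) Solve $\Box h=\frac12\log(v/v_0)-\dv\alpha$, $h(0)=0$. Put $\beta=\alpha-\p h$ and $f=2\re h+Ct$. Then
$$g=\hat g+\p\bar\p f+\cD\beta,\qquad\p_t\beta=L\beta+E,\qquad E_j=-g^{p\bar q}\hat T_{jp\bar q}-(\alpha_1)_j ,$$
$$\Box f=\tr_\omega\hat\omega+\log(v/v_0)+C-2 .$$
Since $\log(v/v_0)$ is bounded, $|E|\le C\Theta^{1/2}$. For $C$ large, $c\Theta\le\Box f\le C\Theta$ and $f\ge0$. The parabolic Schwarz lemma $\Box\log\Theta\le C\Theta$ gives $\log\Theta\le C(1+f)$. By (\ref{dm}) and (\ref{mass}), $\int f\,\omega_0^2\le C$.

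Fix $t_0<t<t_*$ and let $M=1+\sup_{X\times[0,t]}f$. For every $\varepsilon>0$ we have $\Theta^{1/2}\le\varepsilon\Theta+1/\varepsilon$. Hence the solution of $\Box y=|E|$, $y(t_0)=0$, is at most $C(\varepsilon M+(t_*-t_0)/\varepsilon)$. Since $\Box|\beta|^2\le2|E||\beta|$, optimizing in $\varepsilon$ gives
\begin{equation}\label{beta}
\sup_{X\times[0,t]}|\beta|\le C(t_0)+C\sqrt{(t_*-t_0)M}.
\end{equation}

4) Take a coordinate ball centred at a point $x$ where $f=M-1$, at the corresponding time. Pairing $\omega$ with $dd^c$ of a cut-off of $\log|\zeta|^2$, and using $dd^c\omega=0$ and (\ref{mass}), we see that the discs through $x$ have bounded mean area. So there is a disc centred at $x$, of definite radius, which has bounded $\omega$-area and on whose boundary $f$ has bounded mean.

Rescale it to the unit disc. Let $a(r)$ be the mean of $f$ on $\{|\zeta|=e^r\}$, and $\mathcal A(r)$ the area enclosed. This circle has length at most $C\mathcal A'(r)^{1/2}$. By Stokes' formula,
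$$a'(r)\ge-Ce^{2r}-C\sup|\beta|\,\mathcal A'(r)^{1/2}.$$
Now $\int\mathcal A'\le C$ and $\mathcal A'(r)\le e^{2r+CM}$, whence $\int_{-\infty}^0(\mathcal A')^{1/2}\le C\sqrt M$. With (\ref{beta}) we get
$$M\le C(t_0)\sqrt M+C\sqrt{t_*-t_0}\;M .$$
Choosing $t_0$ close to $t_*$ bounds $M$, and therefore $\Theta$.\qed

\section{Invariant solutions}

In this section $\omega_t$ is an invariant solution of flux $1$.

\subsection{Moment maps}

Since $T_{12k}=\p_kb$, there is a covector-valued function $\mu(z)$ with
$$\p_j\mu_k=g_{jk}+\varepsilon_{jk}b,\qquad\varepsilon_{12}=-\varepsilon_{21}=1 .$$
We let it evolve by $\p_t\mu=2\vartheta$, which is compatible with the evolutions of $g$ and $b$. Define $q,p\in\mathbb R^2$ by
$$\mu(e)=-\varkappa\la q,e\ra\quad\hbox{for all }e\in\mathbb R^2,\qquad p=z-q .$$

\begin{Lem}\label{moment}
1) $\varkappa=1$, $\Box q=\Box p=0$ and $\Box\la q,p\ra=4$.\\
2) $p$ is bounded near each compact part of $\bigcup D_u$, and $q$ near each compact part of $\bigcup D_w$.\\
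3) There are constants $c_u,c_w$ such that, on all of $\tilde X$,
$$\la u,p\ra\ge t+c_u,\qquad\la q,w\ra\ge t+c_w .$$
The differences are $O(e^{-\nu})$ along $D_u$ and $D_w$ respectively.
\end{Lem}
Proof: We have
$$\Delta\mu_k=g^{rs}\p_s(g_{rk}+\varepsilon_{rk}b)=\p_k\log v-2\tau_k=\p_t\mu_k .$$
Hence $\Box\mu=0$, and $\Box(z^k\mu_k)=-2g^{jk}\p_j\mu_k=-4$.

The derivative of $\mu(e)$ in a direction $e'$ is $g(e',e)+b\la e,e'\ra$. With (\ref{bdry}) this gives 2), and shows that $\mu(w)$ is constant on $D_w$. Again by (\ref{bdry}), this constant has time derivative $-1$. Moreover $\mu(w)$ increases along each half-line $z+\mathbb R_+w$, and this half-line converges to $D_w$. Hence $\varkappa\la q,w\ra\ge t+c_w$. The same argument for $\mu(u)-\varkappa\la u,z\ra=-\varkappa\la u,p\ra$ gives $\varkappa\la u,p\ra\ge t+c_u$.

Near $D_u$ we have $q=z+O(1)$, so $\la q,w\ra\to+\infty$. This forces $\varkappa=1$. Finally $\la q,p\ra=-z^k\mu_k$.\qed

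We have $q\circ\gamma=\Gamma q+q_0$ for a constant $q_0$. Adding a constant to $q$, we may assume that $q_0=0$. In the parabolic case this is possible because $q^2$ is constant on $D_w$, so that $q_0$ lies in the image of $\Gamma-1$. We now define functions $A,B,f,G$ on $X\setminus D$.

\medskip\noindent{\bf Hyperbolic case.} The constants $c_u,c_w$ are periodic. Hence lemma \ref{moment} forces $q\in\overline{\cC_1}$ and $p\in\overline{\cC_2}$. Since $p$ is not constant on $D_u$, we have $t+c_u>0$, and likewise $t+c_w>0$. Put
$$A=\min_w\la q,w\ra,\qquad B=\min_u\la u,p\ra,\qquad G=\la q,p\ra-AB,\qquad f=\la q,p\ra-\cN^c .$$
Here $\cN^c$ is a solution of the heat equation on $X\setminus D$ with logarithmic poles of coefficients $c_u,c_w$. By the maximum principle $|\cN^c|\le C(\cN+C)$. Since $q/A\in P_1$ and $p/B\in P_2$, we have $G\ge0$.

\medskip\noindent{\bf Parabolic case.} Along $D_w$ the function $q^1=\mu(u_0)$ increases with $z^2$, and it gains $nq^2$ in one period. So $q^2=t+c_w>0$ on $D_w$. We translate time so that $c_w=0$; the flow then starts at a positive time.

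Write $c_j=c_{u_j}$. Equivariance gives $c_{j+n}=c_j-\rho(j+n)$. Lemma \ref{moment} at the nodes gives $2c_j\ge c_{j-1}+c_{j+1}$. Let $h$ be the concave function on $\{q^2>0\}$ which is linear on the cones of the fan and satisfies $h(u_j)=c_j$. Put
$$A=q^2,\qquad B=\min_j\bigl(\la u_j,p\ra-c_j\bigr),\qquad f=\la q,p\ra-h(q),\qquad G=f-AB,\qquad\cN^c=0 .$$
These functions are $\gamma$-invariant.

Write $q=\sum a_ju_j$ with $a_j\ge0$ and at most two consecutive non-zero terms. Then $\sum a_j=A$ and $f=\sum a_j(\la u_j,p\ra-c_j)$, so $G\ge0$. Since $c_j=-\rho j^2/2n+O(1+|j|)$, we also have
\begin{equation}\label{parab}
B=p^1-\frac{n}{2\rho}(p^2)^2+O(1+|p^2|),\qquad G\ge cA\Bigl(\frac{q^1}A-\frac n\rho\,p^2\Bigr)^2-CA .
\end{equation}
The second inequality is clear for $0\le p^2\le\rho$, and both sides are $\gamma$-invariant.

\medskip
In both cases $A,B\ge t-C$. They are supersolutions, being minima of solutions, and $A-l_1$ and $B-l_2$ are bounded at finite times. After subtracting constants from the $\cN_i$, the maximum principle gives $\cN_1\le A$ and $\cN_2\le B$. Thus
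$$r:=A+B-\cN\ge0 .$$

\subsection{The main estimate}

Consider
\begin{equation}\label{W}
W=f-t\cN+t^2=(A-t)(B-t)+tr+G-\cN^c .
\end{equation}
By 2) and 3) of lemma \ref{moment}, the poles of $f$ and $t\cN$ cancel, so $W$ is bounded at finite times. Moreover $-h(q)$ is a maximum of solutions of the heat equation. Hence, in the viscosity sense,
\begin{equation}\label{boxW}
\Box W\le4+2t-\cN .
\end{equation}

\begin{Prop}\label{inv}
An invariant solution is immortal, and $W\le Ct\log t$ for large $t$.
\end{Prop}
Proof: 1) On a bounded time interval, $W$ is bounded above by (\ref{boxW}). By proposition \ref{extend} it suffices to deduce that $A+B\le l+C$.

In the hyperbolic case we use the following claim: for $K\ge1$,
\begin{equation}\label{claim}
\la q,p\ra\le K(A+B+K)\quad\Longrightarrow\quad A+B\le l+CK .
\end{equation}
To prove it we may assume that $A\ge B$ and $A\ge K$. After applying a power of $\gamma$, the point $q/A$ lies in a fixed compact subset of $\cC_1$. As $\la q/A,p\ra\le3K$ and $p\in\cC_2$, we get $|p|\le CK$. So $B\le CK$ and $z=q+O(K)$, whence $l\ge A-CK$. This proves (\ref{claim}), and its hypothesis holds with $K$ bounded because $W$ is bounded above.

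In the parabolic case all the terms of (\ref{W}) are non-negative, so $G$ and $\min(A,B)$ are bounded. Normalize $0\le p^2\le\rho$. By (\ref{parab}), $q^1/A$ is bounded and $B=p^1+O(1)$. If $A$ is bounded, then $z=(B,0)+O(1)$ and $l\ge B-C$. If $B$ is bounded, then $z=q+O(1)$ has bounded slope and $l\ge A-C$.

2) Since $A,B\ge t-C$, we have $(A-t)(B-t)\ge-C(A+B+1)$. So (\ref{W}) gives
\begin{equation}\label{r}
W\ge(t-C)\,r-C(\cN+C).
\end{equation}
The right-hand side of (\ref{boxW}) is at most $r+C$, and it is positive only where $\cN\le2t+4$. For large $t$ it follows that
$$\Box W\le C+\frac{W_+}{t-C}.$$
Hence $\sup W\le Ct\log t$.\qed

\begin{Cor}\label{cons}
For large $t$ we have, on all of $X\setminus D$,
$$\cN\ge2t-C\log t,\qquad\min(A,B)\le t+C\sqrt{t\log t}.$$
Moreover
\begin{equation}\label{small}
(A-t)(B-t),\quad tr,\quad G\quad\hbox{are at most}\quad Ct\log t .
\end{equation}
This holds everywhere in the parabolic case. In the hyperbolic case it holds wherever $A+B\le Kt$, with $C$ depending on $K$.
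\end{Cor}
Proof: Where $\cN\le2t$, (\ref{r}) gives $r\le C\log t$, and $\cN=A+B-r\ge2t-C\log t$. By (\ref{W}), $(A-t)(B-t)\le Ct\log t+C(A+B)$, which gives the second inequality. Finally (\ref{small}) follows from (\ref{W}).\qed

\section{Behaviour at infinity}

From now on $\omega_0$ is an arbitrary pluriclosed metric of flux $1$. We join it to an invariant metric of its Aeppli class as in 1.2, the invariant metric corresponding to $s=0$.

\subsection{Existence and limit of the energy}

Let $t_*(s)$ be the existence time. It is lower semicontinuous, and $t_*(0)=\infty$ by proposition \ref{inv}. Fix $t_1>0$, and suppose that $t_*(s)\le t_1+1-s$ for some $s$. Let $s_*>0$ be the least such $s$.

For $t<t_*(s_*)$, the segment from $(s_*,t)$ to $(0,t+s_*)$ lies in the domain of existence. By theorem \ref{compare},
$$N^{s_*}(x,t)\le N^0(x,t+s_*)+C .$$
So $N^{s_*}$ is bounded above, and proposition \ref{extend} gives a contradiction. Hence all these flows are immortal and (\ref{shift}) holds.

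\medskip\noindent Proof of theorem \ref{main}, 1): Consider first the invariant solution. By (\ref{psi}) and corollary \ref{cons}, $\psi/2\le t+C\sqrt{t\log t}$. With lemma \ref{energy}, 4), this gives $Z\ge e^{-t-o(t)}$.

On the other hand $\psi\le\cN+C$ by (\ref{psi}), so
$$Z\le C\int e^{\psi/2-\cN}|\Omega|^2\le C\int e^{-\cN/2}|\Omega|^2 .$$
We have $\cN\ge2t-C\log t$, and $\cN\ge l-Ct$ by theorem \ref{compare}. The set $\{l\le R\}$ has $|\Omega|^2$-volume $O(R^2)$. Hence $Z\le t^Ce^{-t}$ for large $t$.

By (\ref{shift}), both bounds on $Z$ hold for the solution starting from $\omega_0$. Since $\lambda$ is non-decreasing, lemma \ref{energy}, 1) gives $\lambda\le1$. Then 2) of the same lemma gives $\lambda(t)\ge1-C\log t/t$, and 3) gives the bound on the volume.\qed

\subsection{Asymptotics of the weighted volume form}

In the hyperbolic case, let $w$ be a vertex of $P_2$, and let $F_w$ be the open edge of $P_1$ on which $\la\cdot,w\ra=1$. Consider the truncated sector
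$$S_w=w+\,]1,\infty[\,\cdot F_w\subset\mathcal H .$$
For a vertex $u$ of $P_1$, define $S_u$ symmetrically.

\begin{Th}\label{asym}
Let $\omega_0$ be any pluriclosed metric of flux $1$.\\
1) If $X$ is parabolic, then for every $x\in X\setminus D$,
$$N(x,t)=\frac n{2\rho}\,t^2+O\bigl(t\sqrt{\log t}\bigr).$$
2) If $X$ is hyperbolic, then $\cN=t+\la z,w\ra+o(t)$, uniformly for $z/t$ in a compact subset of $S_w$. Likewise $\cN=t+\la u,z\ra+o(t)$ on $S_u$.
\end{Th}

By (\ref{shift}) it suffices to treat the invariant solution. We need a lemma.

\begin{Lem}\label{limit}
Let $X$ be hyperbolic, $t\to\infty$ and $z/t\to q_0+p_0\in\mathcal H$. Assume that $p_0\in\p P_2$, $q_0\in A_0\,\p P_1$ with $A_0>1$, and $\la q_0,p_0\ra=A_0$. Then $(q,p)/t$ is bounded, and every limit point $(\bar q,\bar p)$ satisfies
$$\bar p\in\p P_2,\qquad\la q_0,\bar p\ra=A_0 .$$
\end{Lem}
Proof: By proposition \ref{inv}, (\ref{claim}) applies with $K=Ct$. As $l=O(t)$, we get $A+B=O(t)$. In the normalization used to prove (\ref{claim}), $q/t$ and $p/t$ are bounded, and $z/t$ lies in a compact subset of $\mathcal H$. So the power of $\gamma$ used there is bounded, and $(q,p)/t$ is bounded.

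Let $\bar A,\bar B$ be the corresponding limits of $A/t,B/t$. By corollary \ref{cons}, $\la\bar q,\bar p\ra=\bar A\bar B$ and $\min(\bar A,\bar B)=1$. Since $\bar q-q_0=p_0-\bar p$,
$$0=\la\bar q-q_0,\bar p-p_0\ra=\bar A\bar B+A_0-\la\bar q,p_0\ra-\la q_0,\bar p\ra\le(\bar A-A_0)(\bar B-1).$$
Here we used $\la\bar q,p_0\ra\ge\bar A$ and $\la q_0,\bar p\ra\ge A_0\bar B$. If $\bar B>1$, then $\bar A=1$ and the right-hand side is negative. So $\bar B=1$, and both inequalities are equalities.\qed

\noindent Proof of theorem \ref{asym}: 1) Fix $z$. Then $p^2=-A+O(1)$. By (\ref{parab}) and (\ref{small}),
$$q^1=-\frac n\rho A^2+O\bigl(A\sqrt{\log t}\bigr).$$
As $p^1=z^1-q^1$, (\ref{parab}) gives $B=\frac n{2\rho}A^2+O(A\sqrt{\log t})$. In particular $B-t\ge ct^2$, so $A=t+o(1)$ by (\ref{small}). Finally $\cN=A+B+O(\log t)$.

2) Apply lemma \ref{limit} with $p_0=w$ and $q_0\in A_0F_w$. The only point of $P_2$ at which $\la q_0,\cdot\ra=A_0$ is $w$. So $\bar p=w$, $\bar q=q_0$, and
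$$\cN/t\to A_0+1=\la q_0+w,w\ra+1 .$$
The case of $S_u$ is symmetric.\qed

\subsection{Growth of the curvature}

In the hyperbolic case, the limit of $\cN/t$ is discontinuous between two adjacent sectors $S_w$. A point of $X$ crosses this discontinuity in a very short time.

\begin{Prop}\label{jump}
Let $X$ be hyperbolic. For every large $t_1$ there is $x\in X$ such that, with $\theta=\log^2t_1$,
$$N(x,t_1+\theta+1)-N(x,t_1-\theta-1)\ge t_1/2 .$$
\end{Prop}
Proof: Let $u$ be a vertex of $P_1$, and let $[w,w+mu]$, $m\ge1$, be the dual edge of $P_2$. The lattice points adjacent to $u$ on $\p P_1$ are $u-w$ and $(m+1)u+w$. Take a point $x$ with
$$z=t_1(w+Ku),\qquad K=m+2 .$$
Consider the invariant solution at times $t=t_1\pm\theta$, and write
$$p=p_1u+p_2w,\qquad q=q_1u+q_2w,\qquad p_1+q_1=Kt_1,\qquad p_2+q_2=t_1 .$$

By lemma \ref{limit} with $(q_0,p_0)=(Ku,w)$, the limit points of $p/t$ lie on $[w,w+mu]$. Hence
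$$q_2=o(t),\qquad q_1\ge(2-o(1))\,t,\qquad A=q_1+o(t).$$
Then (\ref{small}) gives $B=t+O(\log t)$, and $\cN=(K+1)t-p_1+o(t)$.

Let $q_2^\pm\ge0$ be the positive and negative parts of $q_2$. Pairing $q$ with $w$ and $w+mu$ gives $A\le q_1-mq_2^+$. Pairing $p$ with $u$ and its two neighbours shows that the three numbers
$$d=p_2-B,\qquad p_1+d,\qquad mp_2-p_1+d$$
are non-negative. Since $\la q,p\ra=q_1p_2-q_2p_1$, we obtain
$$G\ge\bigl(q_1-mq_2^+-|q_2|\bigr)\,d+q_2^+\,(mp_2-p_1+d)+q_2^-\,(p_1+d).$$
The three terms are non-negative, and $G\le Ct\log t$. The first one gives $d=O(\log t)$, so that $q_2=t_1-t+O(\log t)$.

At time $t_1-\theta$ we therefore have $q_2\sim\theta$, and the second term gives $p_1=mt+o(t)$. At time $t_1+\theta$ we have $q_2\sim-\theta$, and the third term gives $p_1=o(t)$. So $N(x,\cdot)$ increases by $mt_1+o(t_1)$ between these times. By (\ref{shift}), the same increase, up to a constant, holds for the solution starting from $\omega_0$ once the interval is enlarged by $1$ on each side.\qed

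\noindent Proof of theorem \ref{main}, 2): We have $|\tau|^2+|\p_tg|\le C\Lambda$, so $N(x,t)\le C+Ct\Lambda(t)$. In the parabolic case, theorem \ref{asym} then gives $\Lambda(t)\ge ct$.

In the hyperbolic case let $\Lambda=\Lambda(2t_1)$, and consider times at most $2t_1$. By Duhamel's formula and (\ref{smooth}),
$$|\p\psi|\le C\Lambda\sqrt{t_1}.$$
On an interval $[t,t+1/\Lambda]$ the metrics are uniformly equivalent, and $\log v$ changes by $O(1)$. Let $\delta=(d_t(x,\cdot)^2+1/\Lambda)^{1/2}$. By Hessian comparison and the bound on the torsion, $dd^c\delta\le C\sqrt\Lambda\,\omega_t$ in the barrier sense. Hence
$$\psi(x,t)+C\Lambda\sqrt{t_1}\,\bigl(\delta+C\sqrt\Lambda\,(t'-t)\bigr)+C\Lambda\,(t'-t)$$
is an upper barrier for $\psi$ at times $t'$ in this interval. It follows that
$$N(x,t+1/\Lambda)\le N(x,t)+C\sqrt{\Lambda t_1}.$$
Summing over $O(\theta\Lambda)$ such intervals and using proposition \ref{jump}, we get
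$$t_1\le C\,\Lambda^{3/2}\sqrt{t_1}\,\log^2t_1 .$$
Therefore $\Lambda(2t_1)\ge c\,t_1^{1/3}(\log t_1)^{-4/3}$.\qed

\begin{thebibliography}{OSW}
\bibitem[ASU]{ASU} V. Apostolov, J. Streets, Y. Ustinovskiy, {\it Generalized K\"ahler-Ricci flow on toric Fano varieties}, Trans. Amer. Math. Soc. 375 (2022).
\bibitem[B]{B} N. Buchdahl, {\it A Nakai-Moishezon criterion for non-K\"ahler surfaces}, Ann. Inst. Fourier 50 (2000).
\bibitem[D]{D} G. Dloussky, {\it On surfaces of class VII$_0^+$ with numerically anticanonical divisor}, Amer. J. Math. 128 (2006), 639--670.
\bibitem[FP]{FP} A. Fujiki, M. Pontecorvo, {\it Anti-self-dual bihermitian structures on Inoue surfaces}, J. Differential Geom. 85 (2010).
\bibitem[GJS]{GJS} M. Garcia-Fernandez, J. Jordan, J. Streets, {\it Non-K\"ahler Calabi-Yau geometry and pluriclosed flow}, J. Math. Pures Appl. 177 (2023).
\bibitem[G]{G} P. Gauduchon, {\it La 1-forme de torsion d'une vari\'et\'e hermitienne compacte}, Math. Ann. 267 (1984).
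\bibitem[JS]{JS} J. Jordan, J. Streets, {\it On a Calabi-type estimate for pluriclosed flow}, Adv. Math. 366 (2020).
\bibitem[O]{O} T. Oda, {\it Convex bodies and algebraic geometry}, Springer, 1988.
\bibitem[OSW]{OSW} T. Oliynyk, V. Suneeta, E. Woolgar, {\it A gradient flow for worldsheet nonlinear sigma models}, Nuclear Phys. B 739 (2006).
\bibitem[OAI]{OAI} OpenAI, {\it Global spherical shells on minimal surfaces of class VII}, preprint, 2026.
\bibitem[P]{P} G. Perelman, {\it The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem[S1]{S1} J. Streets, {\it Pluriclosed flow, Born-Infeld geometry, and higher integrability results for generalized K\"ahler manifolds}, Comm. Partial Differential Equations 41 (2016).
\bibitem[S2]{S2} J. Streets, {\it Pluriclosed flow and the geometrization of complex surfaces}, in Geometric Analysis, Birkh\"auser, 2020, 471--510.
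\bibitem[S3]{S3} J. Streets, {\it Scalar curvature, entropy, and generalized Ricci flow}, arXiv:2207.13197.
\bibitem[S4]{S4} J. Streets, {\it Pluriclosed flow on K\"ahler manifolds}, arXiv:2611.11614.
\bibitem[ST1]{ST1} J. Streets, G. Tian, {\it A parabolic flow of pluriclosed metrics}, Int. Math. Res. Not. (2010).
\bibitem[ST2]{ST2} J. Streets, G. Tian, {\it Regularity results for pluriclosed flow}, Geom. Topol. 17 (2013).
\bibitem[SU]{SU} J. Streets, Y. Ustinovskiy, {\it Classification of generalized K\"ahler-Ricci solitons on complex surfaces}, Comm. Pure Appl. Math. 74 (2021).
\bibitem[T]{T} A. Teleman, {\it The pseudo-effective cone of a non-K\"ahlerian surface and applications}, Math. Ann. 335 (2006).
\end{thebibliography}
\end{document}
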